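\documentclass[11pt,a4paper]{amsart}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark} \newtheorem*{rem}{Remark}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\dev}{\mathrm{dev}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dive}{div}
\renewcommand{\tilde}{\widetilde}

\title{Convergence groups, invariant volumes and flag manifolds}
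\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We consider a group that acts by homeomorphisms on two closed manifolds and preserves a smooth volume form on an open subset of their product. If both actions are minimal and strongly proximal, and if the volume form blows up at the boundary of the open set, we prove that the manifolds are opposite flag manifolds of a semisimple Lie group and that the actions are smoothly conjugate to algebraic ones. The group is not assumed to be discrete, finitely generated or cocompact. In rank one, we obtain that a minimal group of homeomorphisms of a closed manifold $N$ which preserves a smooth volume form on pairs of distinct points either preserves a volume form on $N$, or is smoothly conjugate to a group of isometries of a rank one symmetric space acting at infinity. This removes compactness from the theorem of Benoist, Foulon and Labourie on geodesic flows with smooth stable foliation.
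\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Volume preserving pairs of actions} Let $N_1,N_2$ be closed connected manifolds of positive dimension, and let $\rho_i:\Gamma\to\Homeo(N_i)$ be two actions of a group $\Gamma$. Let $M\subset N_1\times N_2$ be a non empty open set, and let $\omega$ be a smooth volume form on $M$. We say that $(\rho_1,\rho_2)$ \textbf{preserves} $(M,\omega)$ if the diagonal action preserves $M$ and the measure defined by $\omega$. Here smooth means $C^\infty$, and a volume form is a positive density, so that orientations play no role. We fix smooth volume forms $dx,dy$ of total mass one on $N_1,N_2$, and write
$$\omega=e^{\sigma(x,y)}\,dx\,dy .$$

Monclair studied the case where $N_1=N_2=\Ss^1$ and $M$ is the complement $M_h$ of the graph of a monotone map $h$. He proved in \cite{Mon14b} that $\rho_1$ is then semi conjugate to a representation in $\PSL(2,\R)$, and conjugate to one when $h$ is a homeomorphism. When $h=Id$ and there is a dense orbit, he obtained a differentiable conjugacy \cite{Mon14a}. His proofs use two tools that are specific to the circle: the convergence group theorem (\cite{Gabai}, \cite{CJ}), and the fact that $\omega$ defines a Lorentz metric whose curvature is a single function. In higher dimensions, convergence groups need not come from Lie groups, and $\omega$ does not define a metric in general. Our goal is to show that an invariant volume form still detects algebraic actions, in every dimension and every rank.

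\subsubsection{Flag manifolds} Let $\g$ be a real semisimple Lie algebra, let $G=\Aut(\g)^\circ$, and let $\pp_1,\pp_2$ be opposite parabolic subalgebras containing no non zero ideal of $\g$. Their $G$-conjugacy classes $F_1,F_2$ are closed manifolds, that we call \textbf{opposite flag manifolds}. We denote by $A$ the finite index subgroup of $\Aut(\g)$ that preserves $F_1$ (hence $F_2$), and by $M_0\subset F_1\times F_2$ the open $G$-orbit formed by opposite pairs.

The cotangent space of $F_i$ at $p_i$ is the nilradical of $p_i$. The Killing form pairs the nilradicals of $p_1$ and $p_2$, and the determinant of this pairing is non zero exactly when $(p_1,p_2)\in M_0$. The inverse of its absolute value is an $A$-invariant volume form $\omega_0$ on $M_0$. It \textbf{blows up}, meaning that its density tends to $+\infty$ at the boundary of $M_0$.

If $\g$ has real rank one, then $F_1=F_2$ is the sphere at infinity of a real, complex, quaternionic or octonionic hyperbolic space $\h$, the group $A$ is $\Isom(\h)$, and $M_0$ is the complement of the diagonal. The first example in higher rank is a projective space and its dual.

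\subsubsection{Boundaries} Following Furstenberg \cite{Fur}, an action on a compact space is a \textbf{boundary action} if it is minimal (all orbits are dense) and strongly proximal (the orbit closure of every probability measure contains a Dirac mass). Lattices and dense subgroups of $G$ act in this way on $F_1$ and $F_2$, and so does every Kleinian group whose limit set is the whole sphere.

\subsection{Results} We start with the complement of a graph.

\begin{theo} \label{main_graph} Let $h:N_1\to N_2$ be a homeomorphism, let $M_h$ be the complement of its graph, and assume that $(\rho_1,\rho_2)$ preserves $(M_h,\omega)$. Assume that $\rho_1$ is minimal and preserves no continuous volume form on $N_1$.

Then $h$ is a smooth diffeomorphism. Moreover, there are a negatively curved symmetric space $\h$ and a smooth diffeomorphism $N_1\to\partial\h$ that conjugates $\rho_1$ to a representation in $\Isom(\h)$ and identifies $\omega$ with a constant multiple of $\omega_0$. \end{theo}

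For a general open set $M$, we write $M_x=\{y\,\vert\,(x,y)\in M\}$ and $M^y=\{x\,\vert\,(x,y)\in M\}$. The directions in which $\omega$ looks like a product measure are:
\begin{align*} K_x&=\{v\in T_xN_1 \,\vert\, \partial_v\sigma(x,\cdot) \text{ is constant on } M_x\},\\ K^y&=\{w\in T_yN_2 \,\vert\, \partial_w\sigma(\cdot,y) \text{ is constant on } M^y\}. \end{align*}
We say that $\omega$ is \textbf{reduced} if $K_x=0$ for at least one $x$ and $K^y=0$ for at least one $y$. This holds for instance if the mixed Hessian $d_xd_y\sigma$ is invertible at one point. The following is our main result.

\begin{theo} \label{main_flag} Let $\rho_1,\rho_2$ be boundary actions such that $(\rho_1,\rho_2)$ preserves $(M,\omega)$. Assume that $\omega$ blows up, or that $\omega$ is reduced.

Then there are opposite flag manifolds $F_1,F_2$, a representation $\rho:\Gamma\to A$ and smooth diffeomorphisms $\Phi_i:N_i\to F_i$ such that $\Phi_i\circ\rho_i(\gamma)=\rho(\gamma)\circ\Phi_i$ for all $\gamma\in\Gamma$ and $i=1,2$. The map $\Phi=\Phi_1\times\Phi_2$ sends $M$ into $M_0$, and $\omega$ is a constant multiple of $\Phi^*\omega_0$. If $\omega$ blows up, then $\Phi(M)=M_0$. \end{theo}

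Since all opposite flag manifolds occur, this is a dynamical characterisation of real flag manifolds. Nothing is assumed on the group $\Gamma$ or on the topology of the $N_i$, not even that they have the same dimension. The actions are only assumed to be continuous.

\subsubsection{On the hypotheses} Minimality is needed, as shown by the deformations of Schottky groups in \cite{Mon14a}. Proximality excludes compact groups and the finite covers of $\PSL(2,\R)$.

Unlike the results of \cite{Mon14b}, Theorem \ref{main_graph} fails for continuous volume forms, even up to topological conjugacy. Indeed, consider a closed negatively curved manifold that is not homotopy equivalent to a locally symmetric one \cite{GT}. By \cite{OU}, a homeomorphism sends its Patterson-Sullivan measure to the Lebesgue measure of the sphere. The Bowen-Margulis current then becomes an invariant continuous volume form on pairs of distinct points, yet the group is not a lattice.

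We do not know the optimal finite regularity (on the circle, $C^2$ is enough \cite{Mon14a}), nor whether a volume form preserved by two boundary actions is always reduced.

\subsection{Geodesic flows} The space of oriented geodesics of a simply connected negatively curved manifold is the space of pairs of distinct points at infinity, and it carries the Liouville measure. For a \emph{closed} negatively curved manifold with smooth stable foliation, Benoist, Foulon and Labourie \cite{BFL} proved, after work of Ghys \cite{Ghys} and Kanai \cite{Kanai}, that the geodesic flow is smoothly conjugate to a locally symmetric one. By \cite{BCG}, the metric is then locally symmetric. Theorem \ref{main_graph} shows that compactness is not needed.

\begin{theo} \label{main_geodesic} Let $V$ be a complete connected Riemannian manifold of dimension at least three, with sectional curvature pinched between two negative constants. Assume that the limit set of $\pi_1(V)$ is the whole sphere at infinity, and that the weak stable foliation of the geodesic flow is smooth.

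Then the geodesic flow of $V$ is smoothly conjugate, by a time preserving map, to that of a negatively curved locally symmetric manifold. If $V$ has finite volume, then $V$ is locally symmetric. \end{theo}

The condition on the limit set is automatic in finite volume. It also holds for many manifolds of infinite volume or of infinite topological type.

\subsection{Related work} The closest earlier results are \cite{Mon14a} and \cite{BFL}. The recent solution of Katok's entropy conjecture \cite{OAI} gives another characterisation of rank one spaces, again among closed Riemannian manifolds.

From \cite{BFL} we take the plan of applying Gromov's open-dense theorem, proving semisimplicity, and then proving completeness. The trace argument for semisimplicity goes back to Koszul's canonical form \cite{Koszul}. In \cite{BFL}, a contact form provides a connection from the start, and a compact phase space provides uniform hyperbolicity and recurrence. We have neither. They are replaced by a convergence property, which we derive from the volume form (Proposition \ref{convergence}), and by the unique continuation principle that follows from it (Lemma \ref{continuation}).

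Three other ideas have known antecedents. Our rigid structure is modelled on finite non degeneracy in CR geometry \cite{BER}. The proof that the actions are smooth is close to the matching functions of Gogolev and Rodriguez Hertz \cite{GRH}. Inverting a developing map by means of a contraction is familiar from the Ferrand-Obata theorem (see \cite{Frances}).

\subsection{Overview} Section \ref{sec:background} gathers the background. In section \ref{sec:convergence} we reduce everything to reduced volume forms and prove the convergence property. We identify the local model in section \ref{sec:local}, and prove Theorems \ref{main_graph} and \ref{main_flag} in section \ref{sec:global}. Section \ref{sec:geodesic} deals with geodesic flows.

\section{Boundaries, flags and rigid structures} \label{sec:background}

From now on, $(\rho_1,\rho_2)$ preserves $(M,\omega)$ and both actions are minimal. We write $\gamma x$ and $\gamma y$ for $\rho_1(\gamma)(x)$ and $\rho_2(\gamma)(y)$, and we fix Riemannian metrics on $N_1$ and $N_2$. The projections of $M$ are open and invariant, so all the slices $M_x$ and $M^y$ are non empty. The two factors play symmetric roles, and we often state a result for only one of them.

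\subsection{Jacobians}

\begin{lemma} For $\gamma\in\Gamma$, the measures $(\gamma^{-1})_*dx$ and $(\gamma^{-1})_*dy$ have continuous positive densities $J^1_\gamma$ and $J^2_\gamma$. On $M$, we have:
\begin{equation} \label{cocycle} \sigma(x,y)=\sigma(\gamma x,\gamma y)+\log J^1_\gamma(x)+\log J^2_\gamma(y). \end{equation} \end{lemma}

\begin{proof} The invariance of $\omega$ means that the product of these two measures has density $e^{\sigma-\sigma\circ\gamma}$ on $M$. Restrict it to a relatively compact box $V_1\times V_2\subset M$ and integrate over one factor. \end{proof}

\subsection{Boundary actions} Consider a boundary action on a closed manifold $N$ of positive dimension. By minimality, \emph{every} Dirac mass lies in the orbit closure of every probability measure. In particular, there is no invariant probability measure, and any finite set can be sent arbitrarily close to any given point. It follows that every non empty closed invariant subset of $N\times N$ meets the diagonal.

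\subsection{Flag manifolds} \label{subsec:flags} We refer to \cite{Knapp} for parabolic subalgebras. Since $\pp_i$ contains no non zero ideal, $\g$ is a Lie algebra of analytic vector fields on $F_i$, and an element of $A$ is determined by its restriction to any non empty open subset of $F_i$.

For $p\in F_1$, the \textbf{cell} $C(p)\subset F_2$ is the set of points opposite to $p$. It is open and dense. If $p'\in C(p)$, then $Z\mapsto\exp(Z)p'$ is a diffeomorphism from the nilradical of $p$ onto $C(p)$. An element $\tau\in A$ that fixes $p$ and $p'$ is linear in these coordinates. Hence, if the eigenvalues of its derivative at $p'$ have modulus less than one, then $\tau^m\to p'$ on all of $C(p)$.

\begin{lemma} \label{liouville} A diffeomorphism between connected open subsets of $F_i$ that preserves the algebra of vector fields $\g$ is the restriction of an element of $A$. \end{lemma}

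\begin{proof} It induces an automorphism of $\g$, which sends the isotropy algebra of a point to that of its image. The isotropy algebra of $p\in F_i$ is $p$ itself. \end{proof}

\subsection{Rigid geometric structures} A \textbf{structure of algebraic type} of order $r$ on a $d$-manifold is a smooth equivariant map from the bundle of $r$-frames to a smooth real algebraic variety, on which the group of $r$-jets of diffeomorphisms of $(\R^d,0)$ acts algebraically. In local coordinates, it is a map $s$ with values in this variety. The structure is \textbf{rigid} if the following holds at every point: when a germ of diffeomorphism $\psi$ has the $r$-jet of the identity, and $\psi^*s$ and $s$ have the same $1$-jet, then $\psi$ has the $(r+1)$-jet of the identity.

\begin{theo}[Gromov \cite{Gromov}, see also \cite{Benoist}, \cite{Feres}] \label{gromov} Assume that the pseudogroup of local automorphisms of a smooth rigid structure of algebraic type has a dense orbit. Then this orbit is open. At each of its points, the germs of Killing fields form a finite dimensional Lie algebra whose values span the tangent space. \end{theo}

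\section{The convergence property} \label{sec:convergence}

\subsection{Reduced volume forms} The annihilator of $K_x$ is spanned by the differentials at $x$ of the functions $\sigma(\cdot,y)-\sigma(\cdot,y')$ for $y,y'\in M_x$. By \eqref{cocycle}, the group permutes these functions up to additive constants.

\begin{prop} \label{smooth} If $\omega$ is reduced, then $\Gamma$ acts by smooth diffeomorphisms, and $K_x=0$, $K^y=0$ for all $x\in N_1$, $y\in N_2$. \end{prop}

\begin{proof} The set $O=\{x\,\vert\,K_x=0\}$ is open and non empty. Assume that $\gamma x\in O$. Near $\gamma x$ there are smooth coordinates of the form $f_j=\sigma(\cdot,y_j)-\sigma(\cdot,y_j')$. The function $f_j\circ\gamma$ differs by a constant from $\sigma(\cdot,\gamma^{-1}y_j)-\sigma(\cdot,\gamma^{-1}y_j')$, so $\gamma$ is smooth near $x$. The area formula gives $\vert\det D\gamma\vert=J^1_\gamma>0$ there. Hence the $f_j\circ\gamma$ are coordinates near $x$, and $x\in O$. This shows that $O$ is invariant, so $O=N_1$, and the argument applies to all $\gamma$ and $x$. \end{proof}

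Assume on the contrary that $K_x\ne0$ for all $x\in N_1$. Choose a point $x_0$ where $\dim K_x$ is minimal, and functions $f_j=\sigma(\cdot,y_j)-\sigma(\cdot,y_0)$ whose differentials at $x_0$ form a basis of the annihilator of $K_{x_0}$. Near $x_0$, the space $K_x$ is contained in the common kernel of the $df_j$, hence equal to it. We obtain a foliated box $O\ni x_0$, relatively compact in $M^{y_0}$, whose \textbf{plaques} have positive dimension and are tangent to $K$. If $x$ and $x'$ are joined by a path contained in a plaque and in $M^y$, then:
\begin{equation} \label{plaque} \sigma(x,y)-\sigma(x',y)=\sigma(x,y_0)-\sigma(x',y_0). \end{equation}

\begin{prop} \label{blow_up} If $\rho_1,\rho_2$ are boundary actions and $\omega$ blows up, then $\omega$ is reduced. \end{prop}

\begin{proof} The function $k=e^{-\sigma}$, extended by $0$, is continuous on $N_1\times N_2$. The function $\kappa(x)=\max_y k(x,y)$ is continuous and positive.

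Assume that $K_x\neq0$ for all $x$, and let $x,x'$ lie on the same plaque of $O$. By \eqref{plaque}, a path in a plaque that starts in $M^y$ cannot leave it, since $\sigma(\cdot,y)$ stays bounded along the path. So the functions $k(x,\cdot)$ and $k(x',\cdot)$ are proportional on $N_2$, with ratio $\kappa(x)/\kappa(x')$. By \eqref{cocycle}, the functions $k(\gamma x,\cdot)$ and $k(\gamma x',\cdot)$ are proportional too, and:
$$\frac{J^1_\gamma(x)}{J^1_\gamma(x')}=\frac{\kappa(\gamma x)\,\kappa(x')}{\kappa(\gamma x')\,\kappa(x)}.$$
This ratio is bounded independently of $\gamma$, $x$ and $x'$. By Fubini's Theorem, the probability measures $J^1_\gamma dx$ give a mass $O(\e)$ to the ball $B(x_0,\e)$, uniformly in $\gamma$. They cannot accumulate on the Dirac mass at $x_0$, which is a contradiction. \end{proof}

\subsection{The complement of a graph} The next proof uses the classical link between the action on triples and north/south dynamics (see \cite{Bowditch}, and \cite{Mon14a} for volume forms).

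\begin{prop} \label{graph} Under the hypotheses of Theorem \ref{main_graph}, $\rho_1$ and $\rho_2$ are boundary actions and $\omega$ is reduced. \end{prop}

\begin{proof} The map $h$ is equivariant. We use it to identify $N_1$ and $N_2$ with a single topological manifold $N$, so that $M$ is the complement of the diagonal.

\medskip\noindent\textbf{The Jacobians are unbounded.} Assume that the functions $\log J^1_\gamma$ are uniformly bounded. Then $f_+=\sup_\gamma J^1_\gamma$ and $f_-=\inf_\gamma J^1_\gamma$ satisfy $f_\pm(x)=f_\pm(\gamma x)J^1_\gamma(x)$. The quotient $f_+/f_-$ is invariant and lower semicontinuous, hence constant by minimality. So $f_+$ is both lower and upper semicontinuous, and $f_+dx$ is an invariant continuous volume form. This is excluded, so there is a sequence $\gamma_m$ such that $\max\vert\log J^1_{\gamma_m}\vert\to\infty$.

\medskip\noindent\textbf{Triples collapse.} Assume that $z_1,z_2,z_3$ are $\e$-separated, as well as their images under some $\gamma$. We write $\asymp$ for equality up to a factor bounded in terms of $\e$. By \eqref{cocycle}, we have $J^1_\gamma(z_i)J^2_\gamma(z_j)\asymp1$ for $i\ne j$, so the three numbers $J^2_\gamma(z_j)$ are comparable. For any $x\in N$, there is $j$ such that $d(x,z_j)\ge\e/2$ and $d(\gamma x,\gamma z_j)\ge\e/2$. Hence $J^1_\gamma(x)\asymp1/J^2_\gamma(z_1)$, and $J^1_\gamma\asymp1$ since its integral is one. Consequently, for each $\e$, only finitely many $\gamma_m$ admit such a triple.

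\medskip\noindent\textbf{North/south dynamics.} Take five distinct points and a subsequence along which their images converge. There are at most two limits, so three of the points, say $x_1,x_2,x_3$, have the same limit $b$. Fix $b'\ne b$. We can assume that $a_m=\gamma_m^{-1}b'$ converges to a point $a$.

Let $C\subset N\setminus\{a\}$ be compact and connected, and contain one of the $x_i$. If $\gamma_m(C)$ does not converge to $b$, then along a subsequence there are $z_m\to z$ in $C$ with $d(\gamma_mz_m,b)=\eta$, for some fixed $0<\eta<d(b,b')$. Choosing $x_i\notin\{a,z\}$, the triples $(a_m,z_m,x_i)$ contradict the previous step. Hence $\gamma_m\to b$ locally uniformly on $N\setminus\{a\}$, and therefore $\gamma_m^{-1}\to a$ on $N\setminus\{b\}$.

Composing $\gamma_m$ on the right with a fixed element moves $a$ to any point of its orbit, which is dense. Given a probability measure, we can thus arrange that the mass of $\{a\}$ is arbitrarily small. So the action is strongly proximal.

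\medskip\noindent\textbf{The form is reduced.} Assume that $K_x\ne0$ for all $x$. We claim that $d_x\sigma(x,y)$ does not depend on $y$. In dimension one, this is the assumption. In higher dimension, we arrange that $a$ lies in the box $O$. Let $x\ne b$. The points $z_m=\gamma_m^{-1}x$ tend to $a$, and we choose $z_m'$ on the plaque of $z_m$, converging to a point other than $a$. A smooth arc is nowhere dense, so \eqref{plaque} and continuity show that $\sigma(z_m,\cdot)-\sigma(z_m',\cdot)$ is constant on $N\setminus\{z_m,z'_m\}$. Applying $\gamma_m$ and passing to the limit, we find that $\sigma(x,\cdot)-\sigma(b,\cdot)$ is constant on $N\setminus\{x,b\}$. The claim follows by differentiating in $x$ and by continuity.

Thus $d_x\sigma$ is a smooth one-form on $N_1$, and it is bounded. Every point of $M$ can be joined to a fixed compact subset of $M$ by a path of bounded length in a slice $M^y$, so $\sigma$ is bounded. Then $\omega$ has finite mass, and its projection on $N_1$ is a finite invariant measure. This is impossible for a boundary action. \end{proof}

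\subsection{The general case} Until the end of section \ref{sec:global}, we assume that \emph{$\rho_1,\rho_2$ are boundary actions and $\omega$ is reduced}. They are smooth by Proposition \ref{smooth}, and \eqref{cocycle} shows that the quantity
\begin{equation} \label{pairing} \partial_v\sigma(x,y)-\partial_v\sigma(x,y'),\qquad v\in T_xN_1,\quad y,y'\in M_x, \end{equation}
is invariant under $\Gamma$.

\begin{lemma} \label{duality} If $\gamma_my\to b$ for all $y$ in a dense subset $D\subset N_2$, then the derivative of $\rho_1(\gamma_m^{-1})$ tends to $0$ locally uniformly on $M^b$. \end{lemma}

\begin{proof} We have $K_x=0$ for all $x$, and the unit tangent bundle of $N_1$ is compact. So there are $c>0$ and finitely many pairs $y_j,y_j'\in D$ such that, for every $v\in T_xN_1$, one of these pairs lies in $M_x$ and satisfies:
$$\vert\partial_v\sigma(x,y_j)-\partial_v\sigma(x,y_j')\vert\ge c\vert v\vert.$$
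Let $u$ be a unit vector at a point $x$ of a compact subset of $M^b$. We apply this to $D\gamma_m^{-1}u$ and use the invariance of \eqref{pairing}. For $m$ large, we get:
$$c\,\vert D\gamma_m^{-1}u\vert\le\max_j\vert\partial_u\sigma(x,\gamma_my_j)-\partial_u\sigma(x,\gamma_my_j')\vert.$$
The right hand side tends to $0$ uniformly. \end{proof}

\begin{prop}[Convergence property] \label{convergence} For every $(a,b)\in N_1\times N_2$, there is a sequence $\gamma_m\in\Gamma$ such that $\gamma_m^{-1}\to a$ on $M^b$ and $\gamma_m\to b$ on $M_a$, both in the $C^1$ topology on compact sets. \end{prop}

\begin{proof} Given $b\in N_2$, there are $\alpha_m\in\Gamma$ such that $(\alpha_m)_*dy$ converges to the Dirac mass at $b$. Equivalently, $\alpha_m\to b$ in measure, and we can assume that $\alpha_m\to b$ almost everywhere.

We first check that $M$ is dense. Suppose that it misses an open box $V_1\times V_2$. Finitely many translates of $V_1$ cover $N_1$, so the measure of $N_2\setminus M_x$ is bounded below independently of $x$. But for $x\in M^b$, the measure of $M_{\alpha_m^{-1}x}=\alpha_m^{-1}(M_x)$ tends to one, a contradiction. By Baire's Theorem, $M^b$ is dense for a dense set of points $b$. Since $M$ is open, a diagonal argument shows that the set of pairs $(a,b)$ satisfying the proposition is closed. We can therefore assume that $M^b$ is dense.

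Let $C_1,C_2,\dots$ be the connected components of $M^b$. By Lemma \ref{duality}, up to a subsequence, $\alpha_m^{-1}$ converges locally uniformly on each $C_i$ to a point $a_i$. Choose $\beta_p\in\Gamma$ such that $\beta_p^{-1}a_1,\dots,\beta_p^{-1}a_p$ lie in $B(a,1/p)$. For fixed $p$, we still have $\alpha_m\beta_p\to b$ in measure. If $m(p)$ grows fast enough, then $\gamma_p=\alpha_{m(p)}\beta_p$ tends to $b$ almost everywhere, and $\gamma_p^{-1}\to a$ locally uniformly on $M^b$.

Lemma \ref{duality} gives $D\gamma_p^{-1}\to0$ locally uniformly on $M^b$. Since $M^b$ is dense, the same lemma with the factors exchanged gives $D\gamma_p\to0$ locally uniformly on $M_a$. Together with the almost everywhere convergence, this shows that $\gamma_p\to b$ in the $C^1$ topology on compact subsets of $M_a$. \end{proof}

We call $(x,y)\in M$ a \textbf{saddle} of $\gamma$ if it is fixed by $\gamma$, and if the eigenvalues of $D\gamma$ have modulus greater than one on $T_xN_1$ and less than one on $T_yN_2$.

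\begin{coro} \label{saddles} Saddles are dense in $M$, and $\Gamma$ has a dense orbit in $M$. \end{coro}

\begin{proof} Let $V_1\times V_2\subset M$ be a product of small closed balls with centre $(a,b)$, and let $\gamma_m$ be the sequence associated to $(a,b)$. For $m$ large, $\gamma_m^{-1}$ is a strict contraction of $V_1$ into itself and $\gamma_m$ is a strict contraction of $V_2$ into itself. So $\gamma_m$ has a saddle in $V_1\times V_2$.

Now let $V_1\times V_2$ and $W_1\times W_2$ be open boxes in $M$. Take the sequence associated to a point of $V_1\times W_2$, and choose $x\in W_1$, $y\in V_2$. For $m$ large, the point $(\gamma_m^{-1}x,y)$ lies in $V_1\times V_2$ and its image $(x,\gamma_my)$ lies in $W_1\times W_2$. By Baire's Theorem, there is a dense orbit. \end{proof}

The next two lemmas relate different parts of a slice. They play the role that analyticity would play.

\begin{lemma} \label{continuation} If $v\in T_xN_1$ and $\partial_v\sigma(x,\cdot)$ is constant on a non empty open set $V\subset M_x$, then $v=0$. \end{lemma}

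\begin{proof} Assume that $v\ne0$. Take the sequence associated to $(a,b)$, where $b\in V$ and $a$ is arbitrary. Then $\gamma_m^{-1}x\to a$, and up to a subsequence the unit vectors $v_m$ proportional to $D\gamma_m^{-1}v$ converge to some $u\in T_aN_1$. If $y,y'\in M_a$, then $\gamma_my,\gamma_my'\in V$ for $m$ large, so \eqref{pairing} vanishes on $(v_m,y,y')$. In the limit we get $u\in K_a=0$, which is absurd. \end{proof}

\begin{lemma} \label{same_box} Let $V_1\times V_2\subset M$ be an open box, and let $x,x'\in M^y$. There are points $y'$ arbitrarily close to $y$ such that $(x,y')$ and $(x',y')$ lie in the same translate $\gamma(V_1\times V_2)$. \end{lemma}

\begin{proof} Choose $(a,c)\in V_1\times V_2$, and take the sequence associated to $(a,y)$. For $m$ large, $\gamma=\gamma_m$ and $y'=\gamma_mc$ are suitable. \end{proof}

\section{The local model} \label{sec:local}

A \textbf{local automorphism} is a diffeomorphism between open subsets of $M$ that is locally a product and preserves $\omega$. A \textbf{Killing field} is a local vector field $Z=(X(x),Y(y))$ that preserves $\omega$, i.e. such that:
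\begin{equation} \label{killing} X\sigma+\dive X+Y\sigma+\dive Y=0. \end{equation}

\subsection{A rigid structure} For $\ell\ge1$ and $q=(x,y)\in M$, let $\F^\ell_q$ be the space of germs of functions at $q$ spanned by the constants and by:
$$(x',y')\mapsto\partial_y^\alpha\sigma(x',y),\qquad (x',y')\mapsto\partial_x^\alpha\sigma(x,y'),\qquad 1\le\vert\alpha\vert\le\ell.$$
It does not depend on the coordinates, and it does not change if we add a function of $x$ and a function of $y$ to $\sigma$. Hence the family $\F^\ell$ is preserved by all local automorphisms. Note that by Corollary \ref{saddles}, every non empty $\Gamma$-invariant open subset of $M$ is dense.

\begin{lemma} \label{finite_order} For $\ell$ large enough, the differentials of the elements of $\F^\ell_q$ span $T_q^*M$ for all $q$ in an invariant dense open set. \end{lemma}

\begin{proof} Let $D^\ell_q\subset T_xN_1$ be the common kernel of the forms $d_x\partial_y^\alpha\sigma(q)$ for $1\le\vert\alpha\vert\le\ell$. Its minimal dimension is attained on an invariant open set, and it is a non increasing function of $\ell$. So for $\ell$ large, $D^\ell=D^{\ell+1}$ is a smooth bundle over a dense open set.

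Fix $x$, and let $v(y)$ be a local section of this bundle. We differentiate the identities $\partial_{v(y)}\partial_y^\alpha\sigma=0$ with respect to $y$. Since $v\in D^{\ell+1}$, we find that the derivatives of $v$ lie in $D^\ell$. Hence the subspace $D^\ell_{(x,y)}\subset T_xN_1$ is locally independent of $y$. If $v$ belongs to it, then $\partial_v\sigma(x,\cdot)$ is constant on an open set, and $v=0$ by Lemma \ref{continuation}. The same holds for the other factor. \end{proof}

\begin{prop} \label{homogeneous} The local automorphisms have an open dense orbit $U\subset M$. At each $q\in U$, the germs of Killing fields form a finite dimensional Lie algebra whose values span $T_qM$. \end{prop}

\begin{proof} Fix $\ell$ as above, and let $\F^{(r)}_q$ be the space of $r$-jets at $q$ of elements of $\F^\ell_q$. The number $e_r=\max_q\dim\F_q^{(r)}$ is bounded and non decreasing, so there is $r\ge2$ with $e_r=e_{r-1}$. On an invariant dense open set $U_0$, both maxima are attained and the conclusion of Lemma \ref{finite_order} holds. There, $\F^{(r)}$ is a smooth subbundle of the bundle of $r$-jets of functions, and it projects injectively to $(r-1)$-jets.

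The two distributions $TN_1,TN_2$, the square of $\omega$ and the bundle $\F^{(r)}$ form a structure $s$ of algebraic type and of order $r$ on $U_0$. Its local automorphisms are exactly those defined above. By Theorem \ref{gromov} and Corollary \ref{saddles}, it remains to check that $s$ is rigid.

We work in coordinates centred at $q$. Let $P$ be a homogeneous polynomial vector field of degree $r$ such that the $r$-jet $Id+P$ preserves $\F^{(r)}_q$. It sends $f\in\F^{(r)}_q$ to $f+df_q(P)$, which has the same $(r-1)$-jet as $f$. So $df_q(P)=0$ for all $f$, and $P=0$ by Lemma \ref{finite_order}.

Now let $\psi(z)=z+R(z)+O(\vert z\vert^{r+2})$, with $R$ homogeneous of degree $r+1$. The $r$-jet of $\psi$ at $z$, recentred at the origin, is $Id+\partial_zR+O(\vert z\vert^2)$, where $\partial_zR$ is the derivative of $R$ in the direction $z$. If $\psi^*s$ and $s$ have the same $1$-jet at $0$, then $\partial_zR$ lies in the Lie algebra of the stabiliser of $s(0)$, so $Id+\partial_zR$ preserves $\F_q^{(r)}$. Hence $\partial_zR=0$ for all $z$, and $R=0$. \end{proof}

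\subsection{The Killing algebra} Let $q=(x,y)\in U$ be a saddle of $\gamma\in\Gamma$, and let $\g$ be the algebra of germs of Killing fields at $q$. The element $\gamma$ induces an automorphism $\gamma_*$ of $\g$.

For $Z=(X,Y)\in\g$, set $\mu_Z=X\sigma+\dive X$. This is the divergence of $X$ along the slice $M^{y'}$, with respect to the volume $e^{\sigma(\cdot,y')}dx$. Local automorphisms preserve these volumes up to constant factors, so the map $Z\mapsto\mu_Z$ is equivariant. In particular, $Z'\cdot\mu_Z=\mu_{[Z',Z]}$.

If $\mu_Z=0$, then $X\sigma$ does not depend on the second variable, and $X=0$ by Lemma \ref{continuation}. If $X=0$, then $Y=0$ by \eqref{killing} and the same lemma. Symmetrically, $Y=0$ implies $X=0$. Hence each of $\mu_Z$, $X$ and $Y$ determines $Z$.

\begin{lemma} The Lie algebra $\g$ is semisimple. \end{lemma}

\begin{proof} Otherwise, the last non zero term $\mathfrak a$ of the derived series of the radical is an abelian ideal preserved by $\gamma_*$. The linear form $\lambda(Z)=\mu_Z(q)$ is $\gamma_*$-invariant. So it vanishes on the $\gamma_*$-invariant complement in $\mathfrak a$ of the generalised eigenspace for the eigenvalue $1$.

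Let $Z=(X,Y)\in\mathfrak a$ lie in this generalised eigenspace. Since $1$ is not an eigenvalue of $D\gamma(q)$, we have $Z(q)=0$. The linear part of $Z$ at $q$ is, up to sign, the map induced by $\ad Z$ on the quotient $T_qM$ of $\g$. It is nilpotent, because $(\ad Z)^2=0$. Its trace on $T_xN_1$ is $\lambda(Z)$, so $\lambda(Z)=0$.

The functions $\mu_Z$ for $Z\in\mathfrak a$ therefore all vanish at $q$. The relation $Z'\cdot\mu_Z=\mu_{[Z',Z]}$ shows that they satisfy a linear system of differential equations along the flow of each $Z'\in\g$. Since $\g$ is transitive, they vanish near $q$. Hence $\mathfrak a=0$, a contradiction. \end{proof}

\begin{lemma} The subalgebras $\pp_1=\{Z\in\g\,\vert\,X(x)=0\}$ and $\pp_2=\{Z\in\g\,\vert\,Y(y)=0\}$ are opposite parabolic subalgebras, and they contain no non zero ideal. \end{lemma}

\begin{proof} An element of an ideal contained in $\pp_1$ has $X=0$ near $x$, so it is zero. The same goes for $\pp_2$.

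The hyperbolic part of $\gamma_*$ in its Jordan decomposition is $\exp(\ad H)$, where $H\in\g$ and $\ad H$ is diagonalisable over $\R$. Since $q$ is a saddle, the eigenvalues of $\ad H$ are positive on $\g/\pp_1=T_xN_1$ and negative on $\g/\pp_2=T_yN_2$. Choose a Cartan subspace $\mathfrak c\ni H$, and positive restricted roots that are non negative on $H$. Then $\pp_2$ contains the corresponding minimal parabolic subalgebra, and $\pp_1$ contains the opposite one. So $\pp_i$ is a parabolic subalgebra, defined by a set $\Theta_i$ of simple roots.

For a set $\Theta$ of simple roots, let $\chi_\Theta$ be the sum, with multiplicities, of the positive roots outside the span of $\Theta$. The trace of the action of $\mathfrak c$ on $T_qM$ is $\chi_{\Theta_1}-\chi_{\Theta_2}$. It is zero, because $\mathfrak c$ vanishes at $q$ and preserves $\omega$. Since $\Theta$ is exactly the set of simple roots orthogonal to $\chi_\Theta$, we get $\Theta_1=\Theta_2$. \end{proof}

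Let $F_1,F_2$ be the flag manifolds defined by $\pp_1,\pp_2$. Sending a point to its isotropy algebra gives $\g$-equivariant local diffeomorphisms $\p_i$ from $N_i$ to $F_i$, defined near $x$ and $y$. The map $\p_1\times\p_2$ sends $\omega$ to a $\g$-invariant volume form, hence to a multiple of $\omega_0$. We rescale $\omega_0$ so that this multiple is one.

We call \textbf{chart} a pair $(\p_1,\p_2)$ of open embeddings $\p_i:V_i\to F_i$, where $V_1\times V_2\subset U$ is a connected open box, such that $\p_1\times\p_2$ takes values in $M_0$ and sends $\omega$ to $\omega_0$. Every point of $U$ lies in a chart, and $\Gamma$ permutes the charts. The Killing algebra of $\omega_0$ is $\g$ at one point of $M_0$, hence at all points. By Lemma \ref{liouville}, two charts at the same point therefore differ by the diagonal action of an element of $A$.

\section{Global conjugacy} \label{sec:global}

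\subsection{A geometric structure on each factor}

\begin{lemma} The second components of the charts form a $\Gamma$-invariant atlas of $N_2$, whose transition maps are locally in $A$. \end{lemma}

\begin{proof} Their domains cover $N_2$ by minimality. Let $(\p_1,\p_2)$ and $(\p_1',\p_2')$ be charts, and let $V$ be a connected open set on which $\p_2$ and $\p_2'$ are both defined. We apply Lemma \ref{same_box} to the domain of a fixed chart. At a dense set of points of $V$, both $\p_2$ and $\p_2'$ differ by elements of $A$ from the second component of one and the same chart. At these points, the algebras of vector fields $\p_2^*\g$ and $(\p_2')^*\g$ have the same germs.

For each $i$, the $i$-jets of either algebra form a vector bundle over $V$, by homogeneity. These two bundles are thus equal, by continuity. Choose $i$ such that an element of $\g$ is determined by its $i$-jet at any point, and let $Y_1,\dots,Y_p$ be a basis of $\p_2^*\g$. If $Y\in(\p_2')^*\g$, then $j^{i+1}Y=\sum c_k\,j^{i+1}Y_k$ for smooth functions $c_k$. Differentiating $j^iY=\sum c_k\,j^iY_k$ gives $\sum dc_k\otimes j^iY_k=0$, so the $c_k$ are constant. Hence the two algebras are equal, and Lemma \ref{liouville} applies. \end{proof}

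We obtain a developing map $\dev:\tilde N_2\to F_2$ and a holonomy morphism $\pi_1(N_2)\to A$. If $(x,y)\in U$ and $\tilde y$ is a lift of $y$, there is a unique germ of chart at $(x,y)$ whose second component is $\dev$ near $\tilde y$. Let $E(x,\tilde y)\in F_1$ be the value at $x$ of its first component. The map $E$ is continuous.

Let $(x,y)\in U$ be a saddle of $\gamma$, and let $\tilde\gamma$ be the lift of $\rho_2(\gamma)$ that fixes $\tilde y$. In this chart $\gamma$ is an element $\tau\in A$, and $\dev\circ\tilde\gamma=\tau\circ\dev$. By \ref{subsec:flags}, $\tau^m\to\dev(\tilde y)$ on the cell $C(E(x,\tilde y))$, and $\tau^{-m}\to E(x,\tilde y)$ on the cell of $F_1$ opposite to $\dev(\tilde y)$. This has two consequences:
\begin{enumerate}
\item The map $\dev$ has a section over $C(E(x,\tilde y))$ passing through $\tilde y$. Indeed, a local section $\varsigma$ extends by the formula $\tilde\gamma^{-m}\circ\varsigma\circ\tau^m$.
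\item Every $p\in F_1$ opposite to $\dev(\tilde y)$ is of the form $E(x',\tilde y)$ with $(x',y)\in U$. Indeed, for $m$ large we have $\tau^{-m}p=E(x'',\tilde y)$ with $x''$ close to $x$, and we take $x'=\gamma^mx''$.
\end{enumerate}

\subsection{Completeness and holonomy}

\begin{lemma} The map $\dev$ is a covering. \end{lemma}

\begin{proof} Fix a Riemannian metric on $F_2$. By compactness, there is $\e>0$ such that every closed ball of radius $3\e$ is convex and contained in a cell.

Let $(x,y)\in U$ be a saddle and $\tilde y$ a lift of $y$. Let $B$ be the closed ball of radius $3\e$ centred at $\dev(\tilde y)$, and choose $p$ with $B\subset C(p)$. By (2), we have $p=E(x',\tilde y)$ for some $x'$. Choose a saddle $(x'',y'')$ close to $(x',y)$, and a lift $\tilde y''$ close to $\tilde y$. Then $B\subset C(E(x'',\tilde y''))$. By (1), $\dev$ has a section over $B$ passing through $\tilde y''$. If $\tilde y''$ is close enough to $\tilde y$, this section passes through $\tilde y$.

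The points $\tilde y$ considered here are dense in $\tilde N_2$. Hence, through every $z\in\tilde N_2$ there is a section defined on $B(\dev(z),2\e)$, and the balls of radius $\e$ are evenly covered. \end{proof}

\begin{lemma} The holonomy is trivial. \end{lemma}

\begin{proof} Let $\delta\in\pi_1(N_2)$, and let $x,\tilde y,\tilde\gamma,\tau$ be as above. Set $b=\dev(\tilde y)$ and $C=C(E(x,\tilde y))$. The stabiliser of $b$ in $A$ has finitely many connected components. Replacing $\gamma$ by a power, we can assume that $\tau$ lies in the identity component, so that it acts trivially on $\pi_1(F_2,b)$. Its lift $\tilde\gamma$ fixes one point of $\dev^{-1}(b)$, hence all of them. Since $C$ is simply connected, $\tilde\gamma^m(z)$ converges for every $z$ in the dense open set $\dev^{-1}(C)$.

Choose $z$ such that $\tilde\gamma^m(z)\to\tilde y$ and $\delta(z)\in\dev^{-1}(C)$. The deck transformations $\delta_m=\tilde\gamma^m\delta\tilde\gamma^{-m}$ send the convergent sequence $\tilde\gamma^m(z)$ to the convergent sequence $\tilde\gamma^m(\delta z)$. The action of $\pi_1(N_2)$ is free and properly discontinuous, so $\delta_m$ is eventually constant. This means that $\delta$ commutes with $\tilde\gamma$.

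The holonomy of $\delta$ thus commutes with $\tau$. It fixes $b$, which is the only attracting fixed point of $\tau$ since $C$ is dense. As the saddle and its lift vary, the points $b$ form a dense subset of $F_2$. So the holonomy of $\delta$ is trivial. \end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main_flag}] By Proposition \ref{blow_up}, we can assume that $\omega$ is reduced. The developing map descends to a covering $\Phi_2:N_2\to F_2$, which is equivariant for a representation of $\Gamma$ in $A$. The pairs of distinct points with the same image form a compact invariant set that misses the diagonal. This set is empty by proximality, so $\Phi_2$ is a diffeomorphism. In the same way, we get an equivariant diffeomorphism $\Phi_1:N_1\to F_1$.

For $q\in U$, the germ of chart at $q$ with second component $\Phi_2$ has first component $\theta(q)\circ\Phi_1$, for some $\theta(q)\in A$. The map $\theta:U\to A$ is locally constant. By Lemma \ref{same_box}, $\theta(x,y)$ does not depend on $x$. So $\theta$ is a locally constant function on $N_2$, hence constant.

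Replacing $\Phi_1$ by $\theta\circ\Phi_1$, the map $\Phi=\Phi_1\times\Phi_2$ is a chart near every point of $U$. Since charts differ by diagonal elements, the two representations of $\Gamma$ in $A$ are equal. We have $\Phi^*\omega_0=\omega$ on $U$, which is dense in $M$. Because $\omega_0$ blows up, this gives $\Phi(M)\subset M_0$ and $\Phi^*\omega_0=\omega$ on $M$. If $\omega$ also blows up, then $\Phi(M)$ is closed in $M_0$. It is dense as well, so $\Phi(M)=M_0$. \end{proof}

\begin{proof}[Proof of Theorem \ref{main_graph}] By Proposition \ref{graph}, Theorem \ref{main_flag} applies. Since $\Phi(M_h)\subset M_0$, the complement of a cell in $F_2$ contains at most one point. It is non empty because $F_2$ is compact, so $\Phi(M_h)=M_0$.

The Bruhat decomposition of $F_2$ therefore has two strata. Equivalently, the orbit of $\chi_{\Theta_2}$ under the Weyl group has two elements. Since $\pp_2$ contains no non zero ideal, $\chi_{\Theta_2}$ is non zero on every simple factor of $\g$, and its orbit spans $\mathfrak c^*$. The sum of the elements of this orbit is zero, so $\dim\mathfrak c=1$.

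Hence $\g$ is simple of real rank one, $F_1=F_2=\partial\h$ and $M_0$ is the complement of the diagonal. In particular, $h=\Phi_2^{-1}\circ\Phi_1$ is a smooth diffeomorphism. \end{proof}

\section{Geodesic flows} \label{sec:geodesic}

This section is devoted to the proof of Theorem \ref{main_geodesic}. Let $\tilde V$ be the universal cover of $V$, let $N$ be its sphere at infinity, and let $\Gamma=\pi_1(V)$.

\subsection{The action at infinity} Each unit tangent sphere of $\tilde V$ meets every weak stable leaf once, transversally. So $N$ has a $\Gamma$-invariant smooth structure for which $v\mapsto(\pi(v),v^+)$ is a diffeomorphism from $T^1\tilde V$ to $\tilde V\times N$. Here $\pi(v)$ is the base point of $v$, and $v^\pm$ are the endpoints of its geodesic. The Busemann functions $\beta_y(p)$, normalised at an origin, are then smooth in $(p,y)$. The weak stable and unstable foliations are transverse, so the Hopf coordinates
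$$(x,y,t)=(v^-,v^+,\beta_{v^+}(\pi(v)))$$
give a diffeomorphism from $T^1\tilde V$ to $M\times\R$, where $M$ is the set of pairs of distinct points of $N$. The flow is the translation $t\mapsto t-s$. An element $\gamma$ acts by $(x,y,t)\mapsto(\gamma x,\gamma y,t+c_\gamma(y))$, where $c_\gamma(y)=\beta_{\gamma y}(\gamma p)-\beta_y(p)$.

Set $B(x,y)=\beta_x(p)+\beta_y(p)$, for any $p$ on the geodesic from $x$ to $y$. This is a smooth symmetric function, and:
\begin{equation} \label{gromov_product} B(\gamma x,\gamma y)-B(x,y)=c_\gamma(x)+c_\gamma(y). \end{equation}
Since $\beta_x+\beta_y$ is critical along that geodesic, the Liouville contact form is $d_yB-dt$.

The Liouville measure induces a smooth invariant volume form on $M$. The limit set is $N$, so the action on $N$ is minimal and has no invariant probability measure. By Theorem \ref{main_graph}, we can assume that $N=\partial\h$ and that $\Gamma$ acts through $A=\Isom(\h)$. Let $B^0$ and $c^0$ be the analogues of $B$ and $c$ for $\h$.

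\subsection{Conjugacy of the flows}

\begin{lemma} \label{same_product} After rescaling the metric of $\h$, there is a smooth function $u$ on $N$ such that $B(x,y)+u(x)+u(y)=B^0(x,y)$. \end{lemma}

\begin{proof} By \eqref{gromov_product}, the tensor $T=d_xd_yB$ is $\Gamma$-invariant. We first show that it is $G$-invariant. Fix $q\in M$. Its stabiliser $L$ in $A$ is the product of a compact group and a one parameter group $\exp(\R H)$. The space $T_qM$ is identified with the sum $\mathfrak m$ of the eigenspaces of $\ad H$ with non zero eigenvalue, and $\mathfrak m$ generates $\g$.

A continuous $\Gamma$-invariant tensor on $M$ is a left $\Gamma$-invariant and right $L$-equivariant map from $A$ to a representation of $L$. If $gq$ is a saddle, then the value of this map at $g$ is fixed by an element of $L$ with a non trivial component in $\exp(\R H)$, so it is annihilated by $H$. By Corollary \ref{saddles}, all its values are annihilated by $H$.

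We apply this to the map $\hat T$ defined by $T$, and to its derivative along the left invariant fields of $\mathfrak m$. At each point, this derivative is a linear map from $\mathfrak m$ to $\ker H$ that commutes with $H$. It is zero, because $\ad H$ is invertible on $\mathfrak m$. So $\hat T$ is constant on $G$, as required.

Since $\dim N\ge2$, the sphere $N$ is simply connected and the slices of $M$ are connected. Using the symmetry of $B$, we can therefore write $B(gx,gy)-B(x,y)=c'_g(x)+c'_g(y)$ for $g\in G$, where $c'$ is a uniquely defined continuous cocycle. Averaging $B$ over a maximal compact subgroup $G_c$ only adds a smooth function of the form $u(x)+u(y)$, so we can assume that $c'$ vanishes on $G_c$.

Such a cocycle is determined by the morphism to $\R$ that it defines on the stabiliser of a point of $N$, and these morphisms form a line. Hence $c'=sc^0$ for some $s\in\R$. The function $B-sB^0$ is then $G$-invariant, so it is a constant, which we absorb in $u$. Evaluating the cocycles at the attracting fixed point of a hyperbolic element of $\Gamma$ shows that $s$ is a ratio of translation lengths. So $s>0$, and we rescale $\h$ to get $s=1$. \end{proof}

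Lemma \ref{same_product} and \eqref{gromov_product} give $c^0_\gamma=c_\gamma+u\circ\gamma-u$. Hence the map
$$(x,y,t)\mapsto(x,y,t+u(y))$$
is a $\Gamma$-equivariant diffeomorphism from $T^1\tilde V$ to $T^1\h$ that commutes with the flows. It also preserves the contact forms, since $d_yB^0-d(t+u(y))=d_yB-dt$. In particular, $\Gamma$ acts properly discontinuously on $\h$, and it acts freely because it is torsion free. The geodesic flow of $V$ is smoothly conjugate to that of $V_0=\h/\Gamma$, and $V$ and $V_0$ have the same volume. This proves the first assertion of Theorem \ref{main_geodesic}.

\subsection{Finite volume} We use two published results.
\begin{itemize}
\item (Biswas \cite{Biswas}) A homeomorphism between the boundaries of two proper, geodesically complete $\mathrm{CAT}(-1)$ spaces that preserves cross ratios extends to a continuous $(1,\log2)$-quasi-isometry. The extension is natural with respect to isometries.
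\item (Storm \cite{Storm}, extending \cite{BCG}) Let $V,V_0$ be oriented complete manifolds of finite volume and of dimension $n\ge3$, with $V_0$ locally symmetric and negatively curved. If there is a proper map $V\to V_0$ of degree $\pm1$, then the volume entropies satisfy $\mathrm{ent}(V)^n\mathrm{vol}(V)\ge\mathrm{ent}(V_0)^n\mathrm{vol}(V_0)$. Equality implies that $V$ is homothetic to $V_0$.
\end{itemize}

Assume that $V$ has finite volume. We rescale $V$ and $V_0$ by the same factor, so that both have curvature at most $-1$, and we pass to the orientation cover if necessary. By Lemma \ref{same_product}, the identity of $N$ preserves cross ratios. It therefore extends to a continuous equivariant $(1,\log2)$-quasi-isometry $\tilde V\to\h$. This map is a homeomorphism at infinity, so it descends to a proper map $V\to V_0$ of degree $\pm1$.

In both spaces, the volumes of unit balls are bounded above and below, so a $(1,\log2)$-quasi-isometry preserves the volume entropy. Since the volumes are also equal, we are in the equality case of Storm's theorem, and $V$ is locally symmetric. This completes the proof of Theorem \ref{main_geodesic}. \qed

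\end{document}
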